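\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\R}{\mathbb{R}}
\def\cC{\mathcal{C}}
\def\cR{\mathcal{R}}

\newtheorem{ttt}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{question}{Question}
\newtheorem{defi}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}

\begin{document}
\title{Transitivity and nonzero exponents imply ergodicity
for dominated diffeomorphisms of three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a smooth conservative diffeomorphism of a closed
three-manifold with a dominated splitting. We prove that every
hyperbolic ergodic component of volume is an open set (mod $0$). The
same holds for components with a zero exponent, unless their stable
and unstable manifolds are jointly integrable. No perturbation or
genericity is involved. In particular, a smooth conservative robustly
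transitive diffeomorphism of a three-manifold with nonzero Lyapunov
exponents is ergodic. The structure theorem holds in any dimension
when the center-stable bundle is two-dimensional.
\end{abstract}

\section*{Introduction}

Let $M$ be a closed connected manifold with a smooth volume $m$,
$m(M)=1$. A conservative diffeomorphism is \emph{robustly transitive}
if all diffeomorphisms $C^1$-close to it have a dense orbit. Such a map
has a dominated splitting \cite{BDP}. Tahzibi \cite{T} asked whether
this topological property forces its metric counterpart.

\begin{question}\label{q}
Is every sufficiently smooth, conservative, robustly transitive
diffeomorphism ergodic?
\end{question}

In dimension three, a conservative diffeomorphism with a dominated
splitting has a uniformly hyperbolic extremal line bundle \cite{BDP}.
So either it or its inverse belongs to the following class.

\begin{defi}
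A conservative diffeomorphism $f$ is \emph{of type $(u,2)$} if it has a
dominated splitting $TM=E^u\oplus E^{cs}$ with $E^u\neq 0$ uniformly
expanded and $\dim E^{cs}=2$. We write $\lambda^s(x)\le\lambda^c(x)$
for the Lyapunov exponents along $E^{cs}$, $W^{uu}$ for the foliation
tangent to $E^u$, and $W^s(x)$, $W^u(x)$ for the Pesin manifolds.
\end{defi}

Conservation of volume gives $\lambda^s<0$, so only $\lambda^c$ can
vanish. Transitivity yields ergodicity as soon as the ergodic
components are open (mod $0$). This is easy where $\lambda^c<0$,
because $W^s(x)$ is then a surface transverse to a continuous foliation
\cite{Pe,BuDP,T}. Where $\lambda^c\ge0$, the Oseledets splitting of
$E^{cs}$ need not be dominated. The stable manifolds are then curves
with no uniform size or direction, and Pesin theory sees a component
only as a union of Cantor sets. These are the ``bad'' components of
\cite{T}. Assuming nonzero exponents, it is shown there that they have
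small measure near a $C^1$-generic map, which gives \emph{almost} robust
ergodicity.

Later work has mostly gone around these components. With three
invariant bundles $E^u\oplus E^c\oplus E^s$ one can use accessibility
\cite{BW,HHU}; see \cite{F} for the transitive maps of that class. With
two bundles, ergodicity is known for $C^1$-generic maps \cite{ACW}, near
generic maps with a minimal strong foliation \cite{NH}, and under
additional dynamical hypotheses or for particular constructions
\cite{An,O,NOH}. Here we deal with the components of an arbitrary
smooth map.

\begin{defi}
The stable and unstable manifolds are \emph{jointly integrable} on a
set $Z$ if the following holds. Whenever $x,y\in Z$ and two points
$z\in W^s(x)$, $z'\in W^s(y)$ lie on one leaf of $W^{uu}$, the holonomy
of $W^{uu}$ carries a neighbourhood of $z'$ in $W^s(y)$ into $W^s(x)$.
\end{defi}

Throughout, \emph{smooth} means of class $C^{N+1}$, where $N$ is the
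integer in \eqref{e.N} below. It depends only on first derivatives and
can be taken constant on a $C^1$-neighbourhood of $f$. In particular
all $C^\infty$ maps are covered.

\begin{ttt}\label{main}
Let $f$ be a smooth conservative diffeomorphism of type $(u,2)$. Then,
up to a set of measure zero, $M$ is the disjoint union of
\begin{itemize}
\item at most countably many open invariant sets, on each of which $f$
is ergodic, and
\item an invariant set $Z$ on which $\lambda^c=0$ and the stable and
unstable manifolds are jointly integrable.
\end{itemize}
In particular every hyperbolic ergodic component of $m$ is open
$(\mathrm{mod}\ 0)$.
\end{ttt}

The second item cannot be omitted: the product of an Anosov map of
$\mathbb T^2$ with the identity of the circle has $Z=M$.

\begin{ttt}\label{erg}
Let $f$ be a smooth conservative diffeomorphism of a closed
three-manifold, with a dominated splitting and with nonzero Lyapunov
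exponents almost everywhere. If $f$ is transitive, it is ergodic. If all
its iterates are transitive, it is Bernoulli.
\end{ttt}

For ergodicity, the hypothesis on exponents can be weakened to
$m(Z)=0$. Two consequences follow.

\begin{cor}\label{robust}
Let $\dim M=3$ and let $f\in\diff^1_m(M)$ be robustly transitive. There
are a $C^1$-neighbourhood $U$ of $f$ and an integer $r$ such that every
conservative $C^r$ map in $U$ with nonzero exponents almost everywhere
is ergodic.
\end{cor}

\begin{cor}\label{minimal}
Let $f$ be as in Theorem \ref{main}, with $W^{uu}$ minimal. Then $f$ is
ergodic unless $m(Z)=1$. If $\lambda^c\neq0$ on a set of positive
measure, then $f$ has nonzero exponents almost everywhere and is
Bernoulli.
\end{cor}

By Theorem \ref{erg}, \emph{every} smooth map in the open sets of
\cite[Theorem 2]{T} is ergodic. For smooth maps this removes both the
word ``almost'' and the genericity from that result. Theorem \ref{erg}
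also applies to the maps of $\mathbb T^3$ shown to be transitive in
\cite{AG}, whenever their exponents are nonzero.

We do not answer Question \ref{q} completely in dimension three. Two
cases are left: transitive maps with $m(Z)>0$, and maps of low
regularity such as $C^{1+\alpha}$.

The proof takes place in a surface transverse to $W^{uu}$. In Section
\ref{s.tubes} we show that a stable manifold which starts in a thin tube
of strong unstable leaves must hit the side of the tube. No
integrability of $E^{cs}$ is assumed. In Section \ref{s.density} we show
that two typical stable curves belong to the same component as soon as a
\emph{single} strong unstable leaf meets both, however exceptional that
leaf may be. In Section \ref{s.open} we build tubes whose sides belong
to a given component, and conclude that their interiors belong to it
too.

Some ideas are borrowed. Enclosing regions by invariant curves is how
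uniqueness of SRB measures is proved for transitive surface maps in
\cite{HHTU}. Dynamically defined density points come from the juliennes
of \cite{PS2,BW}. Those papers need center bunching; we use instead
approximation by polynomials at small scales, in the spirit of Yomdin
\cite{Y}.

\section{Preliminary}

Let $f$ be of type $(u,2)$ and $d=\dim M$. We write $x_j=f^j(x)$ and
${\bf m}(A)=\|A^{-1}\|^{-1}$. For an adapted metric \cite{G} there are a
smooth function $\mu$ and a constant $\gamma>0$ such that, at every
point,
\begin{equation}\label{e.mu}
e^{\gamma}\max\{1,\|Df|E^{cs}\|\}<\mu<e^{-3\gamma}\,{\bf m}(Df|E^u).
\end{equation}
Fix $\Lambda>\max\{\|Df\|,\|Df^{-1}\|\}$ and an integer $N\ge2$ with
\begin{equation}\label{e.N}
e^{\gamma N}>\Lambda^4 .
\end{equation}
The same $N$ serves for $C^1$-nearby maps and for the positive iterates
of $f$. Let $\lambda_1\geq4\gamma$ denote the largest exponent. The
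exponents add up to zero, so
\begin{equation}\label{e.sum}
\lambda^s+\lambda^c+\lambda_1\le0 .
\end{equation}

We use the following classical facts.

\begin{itemize}
\item[(F1)] The foliation $W^{uu}$ is absolutely continuous. In a
foliation box over a uniformly transverse disc, $m$ is comparable, with
uniform constants, to the product of the area of the disc and leaf
volume. See \cite{BW}.

\item[(F2)] For almost every $x$, the sets $W^s(x)$ and $W^u(x)$ are
injectively immersed $C^N$ manifolds, and $W^u(x)$ is a union of leaves
of $W^{uu}$. A set of full measure has full leaf measure in $W^s(x)$ and
$W^u(x)$ for almost every $x$ \cite{Pe,PS1,BP}.

\item[(F3)] Given $\epsilon>0$, every measurable set is (mod $0$) a
countable union of compact \emph{Pesin blocks} $P$. On a block the
exponents vary by less than $\epsilon$. The local stable and unstable
manifolds have uniform size, bounded $C^N$ norm and uniform contraction
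estimates, and they vary continuously in the $C^1$ topology. The
holonomy along the local stable manifolds of $P$ between two smooth
transversals is absolutely continuous. Its Jacobian tends uniformly to
$1$ when the transversals are uniformly transverse, have bounded $C^2$
norm, and become $C^1$-close \cite{Pe,PS1,BP}.

\item[(F4)] Along the forward orbit of $x\in P$ there are Lyapunov
charts. The $j$-th has radius $C^{-1}e^{-\epsilon j}$ and distorts
lengths by at most $Ce^{\epsilon j}$. In these charts $Df$ has Lipschitz
constant at most $Ce^{\epsilon j}$. It is $\epsilon$-close to a linear
map which preserves the Oseledets splitting and whose logarithmic rates
are within $\epsilon$ of the exponents \cite{LY}.

\item[(F5)] The set where all exponents are nonzero is (mod $0$) a
countable union of ergodic components of positive measure. Each is
Bernoulli up to a finite cyclic permutation \cite{Pe}.

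\item[(F6)] A measurable union of stable manifolds coincides (mod $0$)
with a measurable union of unstable manifolds. Indeed both kinds of
sets form the Pinsker algebra \cite[Theorem B]{LY}.
\end{itemize}

For almost every $x$ the forward and backward empirical measures
converge to the same ergodic measure $m_x$. The \emph{component} of $x$
is $C(x)=\{y:m_y=m_x\}$. We call a component $C$ \emph{open} if it
contains almost every point of some nonempty open set. The union $O_C$
of all such open sets is invariant, so $C=O_C$ (mod $0$) by ergodicity.
There are at most countably many open components.

The next lemma is the usual Hopf argument, as in \cite{BuDP,T}.

\begin{lem}\label{negative}
There is a set of full measure with the following property. If $x,y$
belong to it and $\lambda^c(y)<0$, then $C(y)$ is open. If moreover some
leaf of $W^{uu}$ meets both $W^s(y)$ and $W^s(x)\cup W^u(x)$, then
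$m_x=m_y$.
\end{lem}

\begin{proof}
The surface $W^s(y)$ is transverse to $W^{uu}$, so the union $O$ of the
leaves through it is open. By (F2), almost every point of $W^s(y)$ has
backward empirical limit $m_y$. By (F1) so does almost every point of
$O$. Hence $O\subset O_{C(y)}$.

Next apply (F2) to the complement of the null set
$\bigcup_C (O_C\setminus C)$. For typical $x$, almost every point of
$W^s(x)$ and of $W^u(x)$ lies in $C(x)$ and outside this null set. If
one of these manifolds meets the open set $O$, then $C(x)=C(y)$.
\end{proof}

\begin{lem}\label{closure}
For almost every $y$, the closure of $W^s(y)$ contains $W^{uu}(y)$.
\end{lem}

\begin{proof}
Let $B$ belong to a countable basis of open sets. By (F6), the set
$\{y:W^s(y)\cap B\neq\emptyset\}$ is (mod $0$) a union of leaves of
$W^{uu}$. It contains almost all of $B$. So by (F1) it contains almost
every $y$ with $W^{uu}(y)\cap B\ne\emptyset$.
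\end{proof}

\section{Stable manifolds in thin tubes}\label{s.tubes}

A curve tangent to a non-integrable plane field can climb along a
transversal by spiralling around it. We show that stable manifolds
cannot do so. In the exponential chart at $y$ we write
$v=v^{cs}+v^u\in E^{cs}(y)\oplus E^u(y)$, and we put
$B_\rho(y)=\{|v^{cs}|<\rho,\ |v^u|<2\rho\}$.

\begin{pro}\label{spiral}
There is $\rho>0$ such that, for almost every $y$, every path in
$W^s(y)$ which starts at $y$ and stays in $B_\rho(y)$ is contained in
$\{|v^u|\le|v^{cs}|\}$.
\end{pro}

\begin{proof}
The cone field $\cC=\{|v^u|\le\frac12|v^{cs}|\}$ is invariant under
$Df^{-1}$. We will put a forward iterate of the path inside a surface
tangent to $\cC$, and then pull that surface back.

\emph{Sheets.} Fix a small $r>0$. A \emph{sheet} centered at $x$ is a
surface tangent to $\cC$ of the form $\exp_x(\operatorname{graph} g)$.
Here $g$ is a $C^1$ map from the disc of radius $r$ in $E^{cs}(x)$ to
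$E^u(x)$, which vanishes at $0$ and outside the disc of radius $r/5$.
Radii in a sheet refer to the coordinate in $E^{cs}(x)$.

Let $x'$ be a point of a sheet, at a radius between $r/3$ and $r/2$. In
the chart at $x'$, the flat disc $\exp_x E^{cs}(x)$ is a graph through
the origin whose slope tends to $0$ with $r$. Multiply it by a bump
function. If $r$ is small, we obtain a sheet centered at $x'$ which
agrees with the given sheet up to radius $r/10$. We fix such an $r$.

\emph{Short cuts.} Let $c$ be a path as in the statement, let
$B=B_\rho(y)$, and put $V=f^k(B)$. We choose $k$ large and such that
$y_k$ lies in a fixed Pesin block. Then $f^k(c)$ lies in an arbitrarily
small neighbourhood of $y_k$ in its local stable manifold, which is
tangent to $E^{cs}$. So $f^k(c)$ lies in a sheet centered at $y_k$,
within radius $r/10$.

For large $k$, the strong unstable discs of radius $r$ centered in $V$
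lie in the image under $f^k$ of the $\rho$-neighbourhood of $B$. This
image has volume $O(\rho^d)$. By (F1), $V$ meets every sheet in a set of
area $O(\rho^d)$, uniformly in $y$ and in large $k$. We now fix $\rho$
small. Then in every sheet we can select a closed disc $\Delta$, of
radius between $r/3$ and $r/2$, whose boundary meets $V$ in length less
than $r/100$.

\emph{A tree of pieces.} We construct a surface $\Sigma$ without
boundary and an immersion $\iota:\Sigma\to V$ tangent to $\cC$. Take the
selected disc $\Delta$ of the sheet containing $f^k(c)$. The first piece
is the universal cover of the component of $\Delta\cap V$ that contains
$f^k(c)$. Each of its boundary components is an open arc which covers,
one-to-one, a component $\sigma$ of $\partial\Delta\cap V$. We call these
arcs \emph{exits}.

For each exit, choose $x'\in\sigma$ and a sheet centered at $x'$ as
above, with its selected disc $\Delta'$. The arc $\sigma$ lies in the
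interior of $\Delta'$ and is closed in $\Delta'\cap V$. Take the
universal cover of the component of $\Delta'\cap V$ containing $\sigma$.
A lift of $\sigma$ is a properly embedded line, so it cuts this cover in
two. Keep the half which lies, near the lift, on the outer side of
$\partial\Delta$, and glue it to the exit. The other boundary components
of this half are new exits. Repeat indefinitely.

The pieces fit together because consecutive sheets agree near $\sigma$.
In each piece the entrance is within radius $r/10$ and the exits are
beyond radius $r/3$. So a small disc in a sheet that is contained in $V$
lifts to one piece or to two adjacent pieces. Thus the intrinsic ball in
$\Sigma$ around any point $p$, of radius a fixed multiple of
$\min\{r,\operatorname{dist}(\iota(p),M\setminus V)\}$, is relatively
compact. Consequently a path of finite length in $\Sigma$ has an
endpoint in $\Sigma$, provided its image stays in a compact subset of
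$V$.

\emph{Pulling back.} The immersion $\jmath=f^{-k}\circ\iota:\Sigma\to B$
has the same completeness property. It is tangent to $\cC$, so it has
slope at most $1$ in the chart at $y$. The path $c$ lifts to a path
$\tilde c$ in $\Sigma$, and $\pi=\jmath^{cs}$ is a local diffeomorphism.

Lift through $\pi$, starting at $\tilde c(0)$, the radii of the disc
$\{|v^{cs}|<\rho\}$. The images of the lifts stay in
$\{|v^u|\le|v^{cs}|\}$, so by completeness the lifts exist along the
whole radii. They define a continuous section $s$ of $\pi$ over the
disc. The paths $\tilde c$ and $s\circ\pi\circ\tilde c$ lift the same
path and start at the same point. Hence they are equal, and
$|c^u|\le|c^{cs}|$.
\end{proof}

\begin{lem}\label{cage}
Let $T$ be a two-dimensional disc transverse to $W^{uu}$, and let $p$ be
an interior point of $T$. There is a disc $T_0\subset T$ around $p$ with
the following property. Let $\Gamma\subset T_0$ be a compact set which
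separates $T$, and let $C$ be a component. Suppose that almost every $y$
such that $W^s(y)$ meets $\bigcup_{q\in\Gamma}W^{uu}(q)$ belongs to $C$.
Then $C$ is open.
\end{lem}

\begin{proof}
Fix $\ell>0$ much smaller than $\rho$, and take $T_0$ of diameter much
smaller than $\ell$. Some component $D$ of $T\setminus\Gamma$ lies in
$T_0$, and $\partial D\subset\Gamma$. Let $D_t$ be the open tube formed
by the strong unstable discs of radius $t$ centered on $D$.

By Lemma \ref{closure}, for almost every $y\in D_{\ell/10}$ there is a
path in $W^s(y)$ from $y$ that leaves $D_\ell$. Stop it at its first
point on $\partial D_\ell$. This point cannot be on the boundary of one
of the discs of radius $\ell$. Otherwise the chord joining it to $y$
would be almost parallel to $E^u(y)$, contrary to Proposition
\ref{spiral}. So it lies on a leaf through $\partial D$, and $y\in C$.
\end{proof}

\section{Density points along stable curves}\label{s.density}

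The goal of this section is the following statement. Nothing is assumed
about the leaf that appears in it.

\begin{pro}\label{three}
There is an invariant set $\cR$ of full measure such that, if
$x,y\in\cR$ and some leaf of $W^{uu}$ meets both $W^s(x)$ and $W^s(y)$,
then $m_x=m_y$.
\end{pro}

By Lemma \ref{negative} we need only consider points with
$\lambda^c\ge0$. Their stable manifolds are curves, and
$\lambda^s\le-4\gamma$ by \eqref{e.sum}. Conservation of volume makes the
direction of these curves almost Lipschitz.

\begin{lem}\label{holder}
Let $\beta<1$. If $\epsilon$ is small enough, then for every Pesin block
$P\subset\{\lambda^c\ge0\}$ the tangent line field of the local stable
curves of $P$ is $\beta$-H\"older on their union.
\end{lem}

\begin{proof}
Let $p$ lie on the local stable curve of $x\in P$. Let $q$ lie on
another such curve, at a small distance $\eta$ from $p$. We work in the
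Lyapunov charts along the orbit of $x$, with the exponents of $x$. The
constants in $O(\epsilon)$ depend only on $f$, while $C$ may depend on
$P$. By \eqref{e.sum},
\begin{equation}\label{e.gap}
\lambda^c-\lambda^s\ge\lambda_1\ge4\gamma .
\end{equation}
The point $q_j$ stays in the $j$-th chart, with
$|p_j-q_j|\le Ce^{(\lambda_1+O(\epsilon))j}\eta$, for all $j\le J$, where
$J$ satisfies $e^{(\lambda_1+O(\epsilon))J}\eta\asymp1$.

Let $e$ be a unit tangent vector to the stable curve at $q$. Suppose
that $Df^je$ is outside the cone of slope $1$ around the stable axis of
the chart. Then it stays outside up to time $J$, and its length is
multiplied by at least $e^{\lambda^c-O(\epsilon)}$ at each step. Before
time $j$, the factor was at least $e^{\lambda^s-O(\epsilon)}$. Since
$|Df^Je|\le Ce^{(\lambda^s+O(\epsilon))J}$, we get
$J-j\le O(\epsilon)J+C$. So the stable directions at $p_j$ and $q_j$
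both have slope at most $1$ for $j\le J'$, where
$J'=(1-O(\epsilon))J-C$.

On such slopes, one backward step is a contraction by
$e^{\lambda^s-\lambda^c+O(\epsilon)}$. It depends on the base point with
Lipschitz constant $Ce^{\epsilon j}$. So the two slopes at time $0$
differ by at most
\[
C\sum_{j<J'}e^{(\lambda^s-\lambda^c+\lambda_1+O(\epsilon))j}\eta
+2e^{(\lambda^s-\lambda^c+O(\epsilon))J'} .
\]
By \eqref{e.gap} this is at most $C\eta^{1-O(\epsilon)}$.
\end{proof}

Fix $\kappa\in(0,\frac12)$ with $(\max\mu)^{2\kappa}<e^\gamma$, and put
$a_n=e^{-\gamma\kappa n/2}$. Fix $\beta<1$ so close to $1$ that
\begin{equation}\label{e.beta}
a_n\Lambda^{4(1-\beta)n}\to0 .
\end{equation}
From now on the blocks in $\{\lambda^c\geq0\}$ satisfy Lemma
\ref{holder} for this $\beta$.

At each point $x$ of such a block we choose a \emph{straight chart}
$(X,Y,W)\in\R\times\R\times\R^{d-2}$. In it, $x$ is the origin, the
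local stable curve of $x$ is the $X$-axis, $E^{cs}(x)=\{W=0\}$ and
$E^u(x)=\{X=Y=0\}$. On a given block these charts have uniform size, and
they and their inverses have bounded $C^N$ norm. We write $\Xi=(Y,W)$.

\begin{lem}\label{parallel}
Let $A\subset\{\lambda^c\ge0\}$ be measurable. For almost every $x\in A$
there are a block $P\subset A$ and, for all large $n$, integers
$k=k(n)\in[\kappa n,2\kappa n]$ with $x_k\in P$, such that the following
holds.

Let $R>0$, and let $\delta_n\ge\Lambda^{-4n}$ satisfy $\delta_n=o(a_n)$.
There are sets $K_n\subset B(0,R\delta_n)\subset\R^{d-1}$ of relative
measure tending to $1$, and maps $h_q:[-a_n,a_n]\to\R^{d-1}$ for
$q\in K_n$, such that, in the straight chart at $x_k$:
\begin{enumerate}
\item the graph $\Xi=h_q(X)$ lies in the stable curve of a point of $P$;
\item $h_q(0)=q$ and $a_n\sup|h_q'|=o(\delta_n)$, uniformly in $q$;
\item the map $(X,q)\mapsto(X,h_q(X))$ is injective and multiplies
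Lebesgue measure by $1+o(1)$, uniformly.
\end{enumerate}
\end{lem}

\begin{proof}
By the Lebesgue density theorem and Egorov's theorem, each block
$P\subset A$ is (mod $0$) a countable union of sets $P'$ such that the
density of $P$ in $B(p,t)$ tends to $1$ as $t\to0$, uniformly in
$p\in P'$. Almost every $x\in P'$ returns to $P'$ with a positive
limiting frequency. So for large $n$ it has a return time
$k\in[\kappa n,2\kappa n]$.

Consider a point of $P$ at distance $O(\delta_n)$ from $x_k$. Its stable
curve is a graph $\Xi=h(X)$ over $[-a_n,a_n]$. Comparison with the
$X$-axis by Lemma \ref{holder} gives $|h'|\le C|h|^\beta$. By
\eqref{e.beta}, $a_n\delta_n^\beta=o(\delta_n)$. Hence $h$ remains
$O(\delta_n)$ on $[-a_n,a_n]$, and $a_n\sup|h'|=o(\delta_n)$.

Two such graphs are equal or disjoint, and we label them by $q=h(0)$.
Property 3 follows from (F3), applied to the hyperplanes
$\{X=\mathrm{const}\}$, and Fubini's theorem. Finally, these graphs fill
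all but a vanishing proportion of the set
$\{|X|\le\delta_n,\ |\Xi|\le R\delta_n\}$. By properties 2 and 3, their
labels fill all but a vanishing proportion of $B(0,R\delta_n)$.
\end{proof}

We now define a notion of density that depends only on the past of a
point. Put
\[
\mu_n(z)=\prod_{j=1}^n\mu(z_{-j}),\qquad
\varepsilon_n(z)=e^{-2\gamma n}/\mu_n(z)\ \ge\ \Lambda^{-n}.
\]

\begin{defi}
A point $z$ is a \emph{backward density point} of an invariant set $A$
if the density of $A$ in the ball $B(z_{-n},\varepsilon_n(z))$ tends to
$1$ as $n\to\infty$.
\end{defi}

\begin{lem}\label{leaf}
A leaf of $W^{uu}$ cannot contain both a backward density point of $A$
and a backward density point of $M\setminus A$.
\end{lem}

\begin{proof}
Let $z'\in W^{uu}(z)$. Since $\mu$ is smooth, the ratio
$\varepsilon_n(z')/\varepsilon_n(z)$ has a positive finite limit. By
\eqref{e.mu},
$\operatorname{dist}(z_{-n},z'_{-n})=o(\varepsilon_n(z))$. So the
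intersection of the two balls is a definite proportion of each.
\end{proof}

The forward images of these balls may be very eccentric, folded, and
tangent to the stable curves. The next lemma will show that they are
nevertheless almost polynomial. It is a finite-time version of the
plaque family theorem of \cite{HPS}.

\begin{lem}\label{plaque}
Given $L_0$, there are $r_0,C>0$ with the following property. In the
exponential chart at a point $p$, let $\Sigma$ be the graph of a map $g$
from the disc of radius $r_0$ in $E^{cs}(p)$ to $E^u(p)$. Suppose
$|g|\le r_0$, $|Dg|\le1$ and $\|g\|_{C^N}\le L_0$.

Then for every $l\ge1$ the surface $f^{-l}(\Sigma)$ contains a graph of
slope at most $1$ over the disc of radius $r_l=r_0/\mu_l(p)$ in
$E^{cs}(p_{-l})$. Let $G(v)$ be its point above $r_lv$, for $|v|\le1$.
Then $\|f^l\circ G\|_{C^N}\le C$. Two initial graphs at $C^0$ distance
$t$ give graphs at distance at most $t\,e^{-2\gamma l}/\mu_l(p)$.
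\end{lem}

\begin{proof}
Rescale the exponential chart at $p_{-j}$ by $1/r_j$. Since $\mu>1$ we
have $r_j\le r_0$. So on the unit box, $f$ differs from its linear part
$Df/\mu$ by $O(r_0)$ in the $C^N$ norm. By \eqref{e.mu}, this linear
part contracts $E^{cs}$ by $e^{-\gamma}$ and expands $E^u$ by
$e^{3\gamma}$.

We thus have a uniformly hyperbolic sequence of maps. If $r_0$ is small,
the backward graph transform preserves the $1$-Lipschitz graphs in the
unit box and contracts their $C^0$ distance by $e^{-2\gamma}$. The
rescaled graphs satisfy
\[
f^u(v,g_{j+1}(v))=g_j(b_j(v)),\qquad b_j(v)=f^{cs}(v,g_{j+1}(v)),
\]
where the $b_j$ are uniform contractions of the unit disc.

Differentiate this identity $i$ times, for $2\le i\le N$. We get
$\|D^ig_{j+1}\|\le\theta\|D^ig_j\|+C_i$, where $\theta<1$ and $C_i$
depends only on bounds for derivatives of lower order. By induction on
$i$, the maps $g_j$ and $b_j$ are bounded in $C^N$. The same induction
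bounds the compositions $b_0\circ\dots\circ b_{l-1}$ in $C^N$. This
proves the lemma.
\end{proof}

\begin{lem}\label{density}
Let $A^+$ and $A^-$ be invariant measurable sets that agree
$(\mathrm{mod}\ 0)$. Suppose that $A^+$ is saturated by stable manifolds
and $A^-$ by leaves of $W^{uu}$. Then, for almost every $x\in A^+$ with
$\lambda^c(x)\ge0$, \emph{every} point $z\in W^s(x)$ is a backward
density point of $A^-$.
\end{lem}

\begin{proof}
Apply Lemma \ref{parallel} to $A^+\cap\{\lambda^c\ge0\}$, and take $x$,
$P$ and $k=k(n)$ from it. Let $z\in W^s(x)$ and
$\varepsilon_n=\varepsilon_n(z)$. It suffices to prove the convergence
along some subsequence of any given sequence of integers $n$. In the
straight chart at $x_k$, the point $z_k$ lies on the $X$-axis, at
distance $O(e^{-\gamma k})=o(a_n)$ from the origin.

\emph{Step 1: a parametrization.} Fix a large constant $L$, depending
only on the angle between $E^u$ and $E^{cs}$. For small
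$\omega\in\R^{d-2}$, apply Lemma \ref{plaque} to the plane
$\{W=\omega\}$, with $p=z_k$ and $l=n+k$. Restrict the resulting graph
to the disc of radius $L\varepsilon_n$ in $E^{cs}(z_{-n})$. This is
possible because
\[
L\varepsilon_n/r_l\le Ce^{-2\gamma n}(\max\mu)^k\le Ce^{-\gamma n}.
\]
Let $G_\omega(v)$ be the point of this graph above $L\varepsilon_nv$,
for $v$ in the unit disc of $\R^2$. In the straight chart, put
$F_\omega=f^{n+k}\circ G_\omega$. Then $G_0(0)=z_{-n}$ and
\begin{equation}\label{e.der}
\|D^iF_\omega\|\le Ce^{-i\gamma n},\qquad 1\le i\le N .
\end{equation}

Let $\delta=\delta_n$ be the $C^{N-1}$ norm of $Y\circ F_0$. The
derivative of $F_0$ maps onto the plane $\{W=0\}$, and its smaller
singular value is at least $C^{-1}\varepsilon_n\Lambda^{-n-k}$. As
$k\le n$, for large $n$ we have
\begin{equation}\label{e.delta}
\Lambda^{-4n}\le\delta\le Ce^{-\gamma n}.
\end{equation}
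For $w$ in the unit ball of $\R^{d-2}$, define
\[
\Phi_n(v,w)=F_{\delta w}(v)=(X,Y,W)(v,w).
\]
The graphs $G_\omega$ are pieces of level sets of $W\circ f^{n+k}$,
transverse to the vertical direction $E^u(z_{-n})$. Hence $\Phi_n$ is a
$C^1$ embedding.

\emph{Step 2: the polynomial limit.} By \eqref{e.N}, \eqref{e.der} and
\eqref{e.delta}, the $N$-th derivatives of $Y/\delta$ with respect to
$v$ tend uniformly to $0$. So along a subsequence $Y(\cdot,0)/\delta$
converges in $C^{N-1}$ to a polynomial $\mathsf p$. It has norm $1$ and
vanishes at $0$, so it is not constant.

Each partial derivative of $\Phi_n$ with respect to $w$ is the image
under $Df^{n+k}$ of a vertical vector. By domination its angle with
$E^u$ tends to $0$. Since $W=\delta w$ and the image of $\Phi_n$ shrinks
to the origin, we get $\partial_w(X,Y)=o(\delta)$.

Therefore $Y(\cdot,w)/\delta\to\mathsf p$ in $C^0$, uniformly in $w$. The
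$N$-th derivatives in $v$ are bounded, so by interpolation the first
derivatives in $v$ converge too. Altogether,
\begin{equation}\label{e.limit}
\Xi/\delta\to(\mathsf p(v),w)\ \text{ in } C^1,\qquad
|X|+|DX|\le a_n .
\end{equation}

\emph{Step 3: stable curves almost fill the domain of $\Phi_n$.} Almost
every point $(v,w)$ has $D\mathsf p(v)\ne0$. Near such a point take
smooth coordinates $(\xi,s)\in Q\times J$, where $\xi=(\mathsf p(v),w)$,
$Q\subset\R^{d-1}$ is a box and $J$ is an interval. Let $Q'$ be a compact
box in the interior of $Q$. Take $K_n$ and $h_q$ from Lemma
\ref{parallel}, with $R$ so large that $Q\subset B(0,R)$.

For $q\in K_n\cap\delta Q'$ put $H_q=(\Xi-h_q\circ X)/\delta$. By
\eqref{e.limit} and property 2 of Lemma \ref{parallel}, $H_q$ differs
from $\xi-q/\delta$ by $o(1)$ in the $C^1$ norm, uniformly in $q$. So its
zero set is the graph of a function $\xi=\xi_q(s)$ defined on all of
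$J$. The map $\Phi_n$ sends this curve into the graph of $h_q$, and
hence into $A^+$.

Let $\tau$ be the tangent vector to this curve with $ds(\tau)=1$. Since
$dH_q(\tau)=0$ and $\det\partial_\xi H_q=1+o(1)$, row operations give,
along the curve,
\[
|\det D\Phi_n|=\delta^{d-1}|\det(dX,dH_q)|
=(1+o(1))\,\delta^{d-1}|dX(\tau)| .
\]
We compute the measure of the union of these curves by changing
variables through $\Phi_n$ and then using property 3 of Lemma
\ref{parallel}. It equals
\[
\int_{K_n\cap\delta Q'}\int_J
(1+o(1))\frac{|dX(\tau)|}{|\det D\Phi_n|}\,ds\,dq
=(1+o(1))\,\delta^{1-d}\,|K_n\cap\delta Q'|\,|J| ,
\]
which tends to $|Q'|\,|J|$. Since $Q'$ is arbitrary, the complement of
$\Phi_n^{-1}(A^+)$ in $Q\times J$ has measure tending to $0$. Finitely
many such neighbourhoods cover all but an arbitrarily small part of the
domain of $\Phi_n$. So the same holds in the whole domain.

\emph{Step 4: back to time $-n$.} As $\Phi_n$ is an embedding, we may
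replace $A^+$ by $A^-$ in this conclusion. By Fubini's theorem and
invariance, there are $w_n$ such that $A^-$ has relative area $1-o(1)$
in the disc $G_{\delta w_n}$. This disc is a graph of slope at most $1$
and radius $L\varepsilon_n$. By Lemma \ref{plaque} it passes within
$C\delta\varepsilon_n$ of $z_{-n}$.

Since $L$ is large, the strong unstable discs of radius
$C\varepsilon_n$ centered on it cover $B(z_{-n},\varepsilon_n)$. The set
$A^-$ is saturated by $W^{uu}$, so (F1) gives
$m(B(z_{-n},\varepsilon_n)\setminus A^-)=o(\varepsilon_n^d)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{three}]
For a continuous function $\varphi$, let $\varphi^+$ and $\varphi^-$ be
the upper limits of its forward and backward Birkhoff averages. Lemma
\ref{density} applies to the pair $A^\pm=\{\varphi^\pm>t\}$, and also to
the pair of their complements. Let $\varphi$ run over a countable dense
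set and $t$ over the rationals. Let $\cR$ be an invariant set of full
measure on which all these conclusions hold, as well as Lemma
\ref{negative}.

Suppose $x,y\in\cR$ have $\lambda^c\ge0$ and $m_x\ne m_y$. For one of
our pairs, $x\in A^+$ and $y\notin A^+$. Then $W^s(x)$ consists of
backward density points of $A^-$, and $W^s(y)$ consists of backward
density points of $M\setminus A^-$. By Lemma \ref{leaf}, no leaf of
$W^{uu}$ meets both. The remaining cases are covered by Lemma
\ref{negative}.
\end{proof}

\section{Open ergodic components}\label{s.open}

We shrink $\cR$, using (F2), so that for $x\in\cR$ almost every point of
$W^u(x)$ lies in $C(x)$. Two more lemmas provide the sides of our tubes.
The first plays the role of Sard's theorem in \cite{HHTU}.

\begin{lem}\label{uwall}
Let $x\in\cR$ with $\lambda^c(x)>0$. Then almost every $y$ such that
$W^s(y)$ meets $W^u(x)$ belongs to $C(x)$.
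\end{lem}

\begin{proof}
Suppose not. By Lemma \ref{negative}, the statement fails on a set of
positive measure in $\{\lambda^c\ge0\}$. Iterating forward, we find a
small block $P$ of positive measure, disjoint from $C(x)$, whose local
stable curves all meet the interior of one compact piece $H$ of some
hypersurface $W^u(x_j)$. By (F3) these curves have positive transverse
measure. On their union, $m$ is comparable to the product of that
measure and length.

The intersection points have forward empirical limit different from
$m_x$, so they form a null subset of $H$. By absolute continuity, the
curves that meet $H$ transversally have zero transverse measure. So
almost all the curves are tangent to $H$ somewhere.

For such a curve, the length of its part within distance $t$ of $H$,
divided by $t$, tends to infinity as $t\to0$. By Fatou's lemma, the
volume of the $t$-neighbourhood of $H$ divided by $t$ tends to infinity.
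This is impossible for a compact $C^1$ hypersurface.
\end{proof}

\begin{lem}\label{flank}
The following holds for almost every $x$ with $\lambda^c(x)\ge0$. Let
$T$ be a small disc transverse to $W^{uu}$ having an arc of $W^s(x)$ as a
diameter, and let $I$ be a compact arc in the interior of that diameter.
On each side of the diameter there are paths $I\to T$ which are disjoint
from the diameter, are arbitrarily $C^0$-close to the inclusion, and are
projections along $W^{uu}$ of paths in stable curves of points of $\cR$.
\end{lem}

\begin{proof}
Apply Lemma \ref{parallel} to $\cR\cap\{\lambda^c\ge0\}$, with $R=2$ and
$\delta=\Lambda^{-4n}$. Note that $\delta\Lambda^{3k}\to0$. For large
$n$, the image of the diameter under $f^k$ lies in the segment
$|X|\le a_n$ of the $X$-axis. Choose
$q^\pm=(\pm\delta,0)+o(\delta)$ in $K_n$. For $p\in I$ with
$f^k(p)=(X,0)$, put
\[
\hat c^\pm(p)=f^{-k}(X,h_{q^\pm}(X)),
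\]
and let $c^\pm(p)$ be its local projection to $T$. Both points are
within $C\delta\Lambda^k$ of $p$.

Let $S$ be the union of the small strong unstable discs centered on the
$X$-axis. Near the origin, $S$ is a topological hypersurface contained
in $\{|Y|\le|W|\}$. It separates $\{Y>|W|\}$ from $\{Y<-|W|\}$, and these
two regions contain $f^k\hat c^+(p)$ and $f^k\hat c^-(p)$ respectively.

In the ball of radius $C\delta\Lambda^k$ around $p$, a point projects to
the diameter if and only if its image under $f^k$ lies in $S$. Indeed,
all the stable arcs and strong unstable discs involved have size
$O(\delta\Lambda^{3k})$ at both times. Hence $c^\pm(p)$ are not on the
diameter.

If they were on the same side, we could join $\hat c^+(p)$ to
$\hat c^-(p)$ in such a ball by a path whose projection avoids the
diameter. Its image under $f^k$ would join the two regions without
meeting $S$, which is impossible.
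\end{proof}

We also need a fact from plane topology. Let $\alpha_1,\alpha_2$ be
disjoint continua in the plane, let $\sigma_1,\sigma_2$ be disjoint
continua, and suppose that each $\alpha_i$ meets each $\sigma_j$. We call
their union a \emph{frame}. A frame separates the plane. Indeed, the
continua $\sigma_1\cup\alpha_1\cup\sigma_2$ and $\alpha_2$ have
disconnected intersection, and by Janiszewski's theorem the union of two
such continua separates \cite[\S 61]{K}.

\begin{proof}[Proof of Theorem \ref{main}]
Components with $\lambda^c<0$ are open by Lemma \ref{negative}.

\emph{Components with $\lambda^c>0$.} By (F5) it is enough to consider
such a component $C$ of positive measure. Let $p$ be a density point of
a block $P\subset C\cap\cR$, and let $T$ be a disc through $p$ tangent to
$E^{cs}(p)$. Let $e^s,e^c\in E^{cs}(p)$ be unit vectors tangent to
$W^s(p)$ and $W^u(p)$ respectively. For small $t$ there is a point
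$p'\in P$ at position $t(e^s+e^c)+o(t)$.

Let $\alpha_1,\alpha_2$ be the projections to $T$ of the stable arcs of
radius $10t$ centered at $p$ and $p'$. After rescaling by $1/t$, they
converge as $t\to0$ to segments parallel to $e^s$ through $0$ and
$e^s+e^c$. In the same way, the local unstable manifolds of $p$ and $p'$
cut $T$ along arcs $\sigma_1,\sigma_2$ which converge to long segments
parallel to $e^c$ through these two points.

So for small $t$ the four paths form an arbitrarily small frame
$\Gamma$. By Proposition \ref{three} and Lemma \ref{uwall}, almost every
$y$ whose stable manifold meets a leaf of $W^{uu}$ through $\Gamma$ lies
in $C$. By Lemma \ref{cage}, $C$ is open.

\emph{The remaining points.} Let $Z$ be the set of points of $\cR$ whose
component is not open. After removing an invariant null set,
$\lambda^c=0$ on $Z$ and Lemma \ref{flank} holds at every point of $Z$.
Suppose that joint integrability fails, for some $x,y\in Z$,
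$z\in W^s(x)$ and $z'\in W^s(y)\cap W^{uu}(z)$.

Take transverse discs $T$ at $z$ and $T'$ at $z'$ whose diameters are
arcs of $W^s(x)$ and $W^s(y)$. Holonomy identifies a neighbourhood of
$z'$ in $T'$ with a neighbourhood of $z$ in $T$. Use coordinates on $T$
in which the diameter is horizontal, at height $0$. Let $T_0$ be the disc
given by Lemma \ref{cage} at $z$, and let $I$ be an arc of the diameter
around $z$ in the interior of $T_0$.

By assumption, there is an arc of $W^s(y)$ starting at $z'$ whose image
$\sigma_1$ is as small as we like and ends off the diameter, say at
height $h>0$. We take $\sigma_1$ in the interior of $T_0$ and in the open
vertical strip over $I$.

By Lemma \ref{flank} for $x$, there is a projected stable path
$\alpha_1$ close to $I$, with heights in $(0,h/2)$. By the same lemma
there is a second one, $\alpha_2$, whose heights are positive and smaller
than all those of $\alpha_1$. The path $\sigma_1$ runs from height $0$ to
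height $h$, so it meets both.

By Lemma \ref{flank} for $y$, there is a projected stable path
$\sigma_2$, disjoint from $\sigma_1$ and arbitrarily close to it. It
starts below $\alpha_2$ and ends above $\alpha_1$, so it also meets
both.

The four paths form a frame $\Gamma\subset T_0$, and each comes from the
stable curve of a point of $\cR$. Because the paths meet, Proposition
\ref{three} shows that these four points lie in $C(y)$. It also shows
that $C(y)$ contains every point of $\cR$ whose stable manifold meets a
leaf through $\Gamma$. By Lemma \ref{cage}, $C(y)$ is open. This
contradicts $y\in Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{erg}]
Replacing $f$ by $f^{-1}$ if needed, we may assume that $f$ is of type
$(u,2)$. The hypothesis on exponents gives $m(Z)=0$. A transitive map
cannot have two disjoint nonempty open invariant sets, so $f$ is ergodic
by Theorem \ref{main}. If all iterates are transitive, they are all
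ergodic by the same argument, and $f$ is Bernoulli by (F5).
\end{proof}

\begin{proof}[Proof of the corollaries]
In Corollary \ref{robust}, $f$ has a dominated splitting by \cite{BDP}.
Choose $U$ so that transitivity, the splitting, \eqref{e.mu} and
\eqref{e.N} persist on $U$. Then Theorem \ref{erg} applies with $r=N+1$.

In Corollary \ref{minimal}, suppose $m(Z)<1$. Then there is an open
component $C$. Backward empirical limits are constant on the leaves of
$W^{uu}$. So by (F1), $C$ contains almost every point whose leaf meets
$O_C$. By minimality $m(C)=1$. If $\lambda^c\ne0$ on a set of positive
measure, this argument applies to every iterate of $f$. Then
$\lambda^c\neq0$ almost everywhere, and (F5) gives the Bernoulli
property.
\end{proof}

\end{document}
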